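\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Fatou}{\mathcal{F}}
\newcommand{\Julia}{\mathcal{J}}
\newcommand{\f}{\varphi}
\newcommand{\vp}{\varpi}
\newcommand{\kbar}{\bar{k}}
\newcommand{\fetch}{\mathrm{fetch}}

\begin{document}

\title{Nonarchimedean Julia Sets with Interior Points}
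\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a complete algebraically closed nonarchimedean field, the Julia
set of a rational function is nowhere dense in the projective line. We
prove that this fails in higher dimension. For every prime~$p$ and
every~$N\ge5$ there is an endomorphism of~$\PP^N$, defined over~$\QQ$,
whose Julia set in~$\PP^N(\CC_p)$ contains a wandering neighborhood of
a line. There are such maps in equal characteristic as well, and
membership in their Fatou sets is undecidable. The phenomenon depends
on the field. It does not occur over spherically complete fields, and
over completed Puiseux fields of characteristic zero it occurs exactly
when the residue field has finite transcendence degree.
\end{abstract}

\maketitle

\section*{Introduction}

Throughout, $K$ denotes an algebraically closed field, complete for a
nontrivial nonarchimedean absolute value, and~$\Ocal$ denotes its ring
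of integers. We give~$K^{N+1}$ the sup norm and~$\PP^N(K)$ the chordal
metric
\[
  \Delta(P,Q)=\frac{\max_{i,j}|x_iy_j-x_jy_i|}{\|x\|\,\|y\|},
\]
where~$x$ and~$y$ are lifts of~$P$ and~$Q$. Let $\f:\PP^N\to\PP^N$ be a
morphism of degree~$d\ge2$ over~$K$. A point lies in the \emph{Fatou
set}~$\Fatou(\f)$ if the iterates of~$\f$ are equicontinuous on a
neighborhood of it, and in the \emph{Julia set}~$\Julia(\f)$ otherwise.

For~$N=1$, the Julia set always has empty interior. Indeed,~$\f$ has a
nonrepelling fixed point~\cite{Ben01}, so its Fatou set is nonempty,
and Hsia's version of Montel's theorem~\cite{Hsia} then makes the Fatou
set dense. See~\cite[Chapter~5]{Sil} and~\cite[\S5]{Jon}. This is one
of the basic differences from complex dynamics, where a Latt\`es map is
chaotic on the whole sphere.

Kawaguchi and Silverman~\cite{KS} developed the theory in dimension~$N$.
They showed that~$\Fatou(\f)$ is the set on which the Green function
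\begin{equation}
  \label{eqn:green}
  \hat g_\Phi(P)=\lim_{n\to\infty}d^{-n}\log\|\Phi^n(x)\|-\log\|x\|
\end{equation}
is locally constant, where~$\Phi$ lifts~$\f$ and~$x$ lifts~$P$. This
function is a uniform limit of locally constant functions, but that
says nothing about the size of~$\Fatou(\f)$. Rodr\'iguez
V\'azquez~\cite[\S7]{RV}, who carried the theory over to Berkovich
space, asks even whether the Fatou set can be empty. In this article we
study whether it must be dense, and we find that the answer depends on
the arithmetic of~$K$.

Let~$k$ be one of the following fields with its $\vp$-adic absolute
value:
\begin{equation}
  \label{eqn:fields}
  \QQ\quad(\vp=p),\qquad \FF_p(\vp),\qquad
  \QQ(\lambda_1,\dots,\lambda_\rho,\vp)\quad(\rho\ge0).
\end{equation}
In the last two cases~$\vp$ and the~$\lambda_i$ are indeterminates. We
write~$\CC_k$ for the completion of an algebraic closure~$\kbar$. Up to
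rescaling the absolute value, every~$K$ contains one of the
fields~$\CC_k$. Our main result is the following.

\begin{theorem}
\label{thm:main}
Let~$k$ be as in~\eqref{eqn:fields}, let~$K=\CC_k$, let~$N\ge5$, and put
\[
  U=\bigl\{(x_0:\dots:x_N)\in\PP^N(K) :
     \max\{|x_0|,|x_1|\}=\|x\|\bigr\}.
\]
For every sufficiently large~$d$ there is a morphism
$\f:\PP^N\to\PP^N$ of degree~$d$, defined over~$k$, with the following
properties.
\begin{itemize}
\item[(a)]
The open set~$U$ is contained in~$\Julia(\f)$. Thus~$\Fatou(\f)$ is not
dense, and~$\hat g_\Phi$ is nonconstant on every ball in~$U$.
\item[(b)]
The sets $U,\f(U),\f^2(U),\dots$ are pairwise disjoint.
\item[(c)]
No algorithm decides whether a given point of~$\PP^N(k)$ lies
in~$\Fatou(\f)$.
\end{itemize}
\end{theorem}

The set~$U$ is a neighborhood of a line and contains the closed unit
polydisk. After a diagonal change of coordinates, the Fatou set of~$\f$
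lies in as thin a neighborhood of the subspace $x_0=x_1=0$ as we wish.
The next theorem, which is much more elementary, shows that some
restriction on~$K$ is needed.

\begin{theorem}
\label{thm:large}
Suppose that~$K$ is spherically complete, or that its residue field has
infinite transcendence degree over the prime field, or that~$|K^*|$ has
infinite rational rank. Then~$\Fatou(\f)$ is dense for every~$N$ and
every morphism $\f:\PP^N_K\to\PP^N_K$ of degree at least~$2$.
\end{theorem}

In particular, the map of Theorem~\ref{thm:main} acquires a dense Fatou
set over a spherical completion of~$\CC_k$. Together the two theorems
give an exact criterion for Puiseux fields.

\begin{corollary}
\label{cor:puiseux}
Let~$K$ be the completed field of Puiseux series over an algebraically
closed field~$\kappa$ of characteristic zero. The Julia sets of all
endomorphisms of all projective spaces over~$K$ are nowhere dense if
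and only if~$\kappa$ has infinite transcendence degree over~$\QQ$.
\end{corollary}

\begin{remark}
Over~$\CC$, Forn\ae ss and Sibony~\cite{FS} found endomorphisms
of~$\PP^2$ whose Julia set has interior points without being the whole
space. For a finite extension~$L$ of~$\QQ_p$, Fan, Fan, Mwanis and
Wang~\cite{FFMW} gave rational functions that are nowhere
equicontinuous on~$\PP^1(L)$. These maps are built from the expanding
map $(z^p-z)/p$ of~$\ZZ_p$ studied by Woodcock and Smart~\cite{WS}, and
their degree grows with the residue field of~$L$. Over~$\CC_p$ a single
map has to expand at points of every residue degree and every
ramification index.

DeMarco and Mavraki~\cite{DM} consider rational functions over the
function field of a curve over a number field. They prove that the
rational points that are Fatou at every place are dense, and they
conjecture that all other rational points are preperiodic. By
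Theorem~\ref{thm:main} for $k=\QQ(\vp)$, neither statement extends
to~$\PP^5$.

We do not know whether Theorem~\ref{thm:main}(a) holds for $N=2,3,4$,
and we do not treat the question of nonemptiness. We have also made no
attempt to estimate the degree~$d$.
\end{remark}

The idea of the proof is to make the orbit of~$U$ travel along a network
of invariant linear subspaces. The distances to two of these subspaces
serve as counters, and with them~$\f$ runs a universal computer. The
counters have the same values at all points of~$U$. From time to time
the computer applies an arithmetic operation to three other
coordinates, which do depend on the point. Its program takes the
algebraic points of~$U$ one after another, computes where each one has
been sent, and steers it until a small ball around it has been stretched
to a definite size. The program is encoded in the position of~$U$, so it
refers to itself, and Kleene's recursion theorem supplies it.

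We borrow Conway's encoding of register machines~\cite{Con}. Simulating
machines by dynamical systems is a familiar idea over the real numbers;
see for example~\cite{Moo}. Longer and longer passages near fixed points
also occur in Benedetto's wandering domains~\cite{Ben02}.

Section~\ref{sec:large} recalls what we need from~\cite{KS} and proves
Theorem~\ref{thm:large}. Section~\ref{sec:models} introduces finitely
many maps of a neighborhood of a line in~$\PP^5$ that perform arithmetic
operations. Section~\ref{sec:machines} describes the computer, and
Section~\ref{sec:gluing} assembles these data into one morphism.
Section~\ref{sec:expansion} shows how to produce expansion at one
algebraic point. Section~\ref{sec:proof} treats all algebraic points in
turn and proves Theorem~\ref{thm:main} and
Corollary~\ref{cor:puiseux}.

\section{The Fatou set over large fields}
\label{sec:large}

We begin with three known facts. They are taken from Theorem~1,
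Section~5 and Section~6 of~\cite{KS}, respectively.

\begin{proposition}
\label{prop:KS}
Let $\f:\PP^N_K\to\PP^N_K$ be a morphism of degree~$d\ge2$.
\begin{itemize}
\item[(a)]
A point lies in~$\Fatou(\f)$ if and only if the
function~\eqref{eqn:green} is constant near it.
\item[(b)]
The map $\f:\PP^N(K)\to\PP^N(K)$ is open.
\item[(c)]
Let~$\psi$ be analytic on a closed polydisk of radius $r\in|K^*|$. Then
$|\psi|$ attains a maximum~$\|\psi\|$, and
$|\psi(z)-\psi(z')|\le\|\psi\|\,\|z-z'\|/r$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
After permuting coordinates, a given nonempty open set contains a
polydisk $\{(1:a+bz):z\in\Ocal^N\}$ with $a\in\Ocal^N$ and $0<|b|<1$.
Let $\psi_1,\psi_2,\dots$ list the nonzero coordinates of the
polynomial maps $z\mapsto\Phi^n(1,a+bz)$ for~$n\ge0$. By
Proposition~\ref{prop:KS}(a), it is enough to find a nonempty open
subset of~$\Ocal^N$ on which every~$|\psi_i|$ is constant.

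Suppose that~$K$ is spherically complete. Choose $1=r_1>r_2>\cdots$
in~$|K^*|$ with limit~$r>0$, and put $B_1=\Ocal^N$. Given a closed
polydisk~$B_i$ of radius~$r_i$, let~$B_{i+1}$ be the closed polydisk of
radius~$r_{i+1}$ around a point of~$B_i$ at which~$|\psi_i|$ is
maximal. Proposition~\ref{prop:KS}(c) shows that~$|\psi_i|$ is constant
on~$B_{i+1}$. The intersection of the~$B_i$ is nonempty, so it contains
a polydisk of radius~$r$.

For the other two cases, note that the coefficients of all the~$\psi_i$
lie in a finitely generated field~$K_0$. By Abhyankar's inequality, the
residue field of~$K_0$ has finite transcendence degree and~$|K_0^*|$
has finite rational rank. In the second case we choose $c\in\Ocal^N$
whose coordinates have algebraically independent reductions over the
residue field of~$K_0$. Then~$|\psi_i(z)|$ equals the Gauss norm
of~$\psi_i$ whenever $\|z-c\|<1$. In the third case we choose
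$c\in\Ocal^N$ with $|c_1|,\dots,|c_N|$ multiplicatively independent
modulo~$|K_0^*|$. On the open set where $|z_j|=|c_j|$ for all~$j$, the
terms of each~$\psi_i$ have distinct constant absolute values.
\end{proof}

\section{Maps of a neighborhood of a line}
\label{sec:models}

From now on~$k$ is as in~\eqref{eqn:fields} and~$K=\CC_k$. The
symbol~$O(c)$ stands for a quantity of norm at most~$|c|$, with no
implied constant. Thus a sum of any number of terms~$O(c)$ is again
$O(c)$.

In this section we describe the pieces from which our morphism will be
built. They depend on a power~$\delta$ of~$\vp$ with
$|\delta|\le|\vp|^5$, which is chosen in Section~\ref{sec:gluing}, and
on an integer~$d$ with $|\vp|^{d-2}\le|\vp\delta^2|$. We write vectors
in~$K^6$ as~$(y,s,u)$ with $y,s,u\in K^2$, and we put
$y\wedge s=y_0s_1-y_1s_0$.

\begin{definition}
The \emph{tube} is the open set
\[
  \Tcal=\bigl\{(y:s:u)\in\PP^5(K):
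  \|s-y\|\le|\delta|\,\|y\|,\ \|u-y\|\le|\vp\delta|\,\|y\|\bigr\}.
\]
A lift of a point of~$\Tcal$ is \emph{normalized} if~$\|y\|=1$.
Let~$\Tcal_0$ be the part of~$\Tcal$ where $|y_0|=\|y\|$, and
let~$\Tcal_\infty$ be the rest. On~$\Tcal_0$ we have the
$\Ocal$-valued functions
\[
  x=\frac{y_1}{y_0},\qquad
  \xi=\frac1\delta\Bigl(\frac{s_1}{s_0}-x\Bigr),\qquad
  \tau=\frac1{\vp\delta}\Bigl(\frac{u_1}{u_0}-x\Bigr).
\]
The \emph{registers} of a point of~$\Tcal_0$ are
$(z,w,t)=(x,\xi,\tau)/\vp$. The \emph{working region}~$\Wcal$ is the
part of~$\Tcal_0$ where~$|z|\le1$.
\end{definition}

We shall act on the registers by the \emph{assignments} in the first
column of the following table. Each is paired with two polynomials
in~$x$ and~$\xi$.
\[
\begin{array}{l|l}
  \text{assignment} & (h_1,h_2)\\ \hline
  z\gets0 & (0,\ \xi)\\
  z\gets z\pm1 & (x\pm\vp,\ \xi)\\
  z\gets\lambda_i^{\pm1}z & (\lambda_i^{\pm1}x,\ \xi)\\
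  z\gets z/\vp & (x/\vp,\ \xi)\\
  z\gets zw\quad\text{or}\quad z\gets zt & (x\xi/\vp,\ \xi)\\
  w\gets z\quad\text{or}\quad t\gets z & (x,\ x)\\
  w\gets\vp & (x,\ \vp^2)
\end{array}
\]
The third row is present only when~$k$ involves the~$\lambda_i$.

\begin{definition}
An \emph{operation} is one of the following triples~$(v_0,v_1,h_2)$,
where in the second row~$(h_1,h_2)$ comes from the table above.
\[
\begin{array}{l|ccc}
  & v_0 & v_1 & h_2\\ \hline
  \text{idle} & (1,x) & (0,1) & \xi\\
  \text{arithmetic} & (1,h_1) & (0,\vp^{-1}) & h_2\\
  \fetch_0 & (\vp^{-1},0) & (0,1) & 0\\
  \fetch_\infty & (0,1) & (\vp^{-1},0) & 0
\end{array}
\]
For the idle operation we put~$h_1=x$. The \emph{model} of an operation
is the map $(y,s,u)\mapsto(y',s',u')$ given by
\begin{equation}
\label{eqn:model}
\begin{aligned}
  y'&=y_0^dv_0+y_1^dv_1,\\
  s'&=y_0^{d-1}u_0v_0+y_1^{d-1}u_1v_1
       +\vp^{-1}y_0^{d-2}(y\wedge u)\,(0,1),\\
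  u'&=y'+\vp\delta\,y_0^dh_2\,(0,1).
\end{aligned}
\end{equation}
Here~$v_0$ and~$h_2$ are evaluated at $(y_1/y_0,\xi^*)$, where
$\xi^*=(y\wedge s)/(\delta y_0^2)$. There is one further model, the
\emph{waiting model}
\[
  (y,s,u)\longmapsto(Ay,As,Au),\qquad
  A=\operatorname{diag}\bigl(y_0^{d-1},\ y_0^{d-1}+y_1^{d-1}\bigr).
\]
\end{definition}

Every model~$\Psi$ is a homogeneous polynomial map of degree~$d$, and
it has the form
\begin{equation}
  \label{eqn:split}
  \Psi(X)=y_0^d\,\Psi_0(X/y_0)+y_1^d\,\Psi_1(X/y_1),
\end{equation}
where~$\Psi_0$ and~$\Psi_1$ are polynomial maps over~$k$ that do not
depend on~$d$. We use the decomposition that is visible in the formulas
above.

\begin{lemma}
\label{lem:models}
Let~$X$ be a normalized lift of $P\in\Tcal$, let~$\Psi$ be a model, and
let $X'=\Psi(X)+O(\vp\delta^2)$.
\begin{itemize}
\item[(a)]
The vector~$X'$ lifts a point $P'\in\Tcal$. Moreover $\|X'\|\ge1$, with
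equality for the waiting and idle models.
\item[(b)]
For the waiting and idle models, $P'\in\Tcal_0$ if and only if
$P\in\Tcal_0$. For the model of~$\fetch_*$, where $*\in\{0,\infty\}$,
we have $P'\in\Wcal$ whenever $P\in\Tcal_*$.
\item[(c)]
Let $P\in\Wcal$. For the waiting, idle and arithmetic models, $P'$ lies
in~$\Tcal_0$, and its coordinates satisfy
\[
  (x',\xi',\tau')=
  \begin{cases}
    (x,\xi,\tau)+O(\delta)&\text{(waiting)},\\
    \bigl(h_1(x,\xi),\tau,h_2(x,\xi)\bigr)+O(\delta)
      &\text{(idle, arithmetic)}.
  \end{cases}
\]
\end{itemize}
\end{lemma}

\begin{proof}
The error $O(\vp\delta^2)$ does not affect the inequalities needed
for~(a) and~(b), so for those parts we may take $X'=\Psi(X)$.

We have $\|Ay\|=1$, as one sees from the first coordinate if~$|y_0|=1$
and from the second otherwise. The entries of~$A$ are integral, and the
first coordinate of~$Ay$ is~$y_0^d$. This proves~(a) and~(b) for the
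waiting model.

Now consider an operation. Since $y\wedge s=O(\delta)$, we have
$y_0^3v_0=O(\vp^{-1})$ and $y_0^3h_2=O(1)$. Since~$u-y$
and~$y\wedge u$ are $O(\vp\delta)$, formula~\eqref{eqn:model} gives
\[
  s'-y'=O(\delta),\qquad u'-y'=O(\vp\delta).
\]
So for~(a) we only have to estimate~$\|y'\|$. The idle operation has
$y'=Ay$. For an arithmetic operation, $|y_0'|=1$ if~$|y_0|=1$, and
$|y_1'|=|\vp|^{-1}$ otherwise. For the two fetch operations, $y'$ equals
$(\vp^{-1}y_0^d,y_1^d)$ or $(\vp^{-1}y_1^d,y_0^d)$. Parts~(a) and~(b)
follow.

For~(c) we scale~$X$ so that~$y_0=1$. Then $|y_1|\le|\vp|$, and every
term containing~$y_1^{d-1}$ is $O(\vp^{d-2})$, hence $O(\vp\delta^2)$.
This settles the waiting model. In the other cases we use
$y\wedge u=\vp\delta u_0\tau$ to obtain
\[
  X'=\bigl((1,h_1),\ u_0\,(1,h_1+\delta\tau),\
      (1,h_1+\vp\delta h_2)\bigr)+O(\vp\delta^2),
\]
with the~$h_i$ evaluated at~$(x,\xi^*)$. These values are integral, and
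they equal $h_i(x,\xi)+O(\delta)$, because $|x|\le|\vp|$ and
$\xi^*=s_0\xi=\xi+O(\delta)$. Since~$u_0$ is a unit, the claim follows
from the definitions of~$x$, $\xi$ and~$\tau$.
\end{proof}

Thus the idle operation exchanges~$w$ and~$t$, while an arithmetic
operation acts on~$(z,w)$ and then exchanges~$w$ and~$t$.

\begin{definition}
The finite set~$\Ical$ of \emph{instructions} consists of~$\fetch_0$,
$\fetch_\infty$ and the assignments. To each instruction we attach a
\emph{first} and a \emph{second} operation. For $z\gets zt$ and
$t\gets z$, the first is idle and the second is the corresponding
arithmetic operation. For every other instruction, the first is the
corresponding operation and the second is idle. We also allow a
\emph{blank}, both of whose operations are idle.
\end{definition}

\section{Register machines and a network of counters}
\label{sec:machines}

In this section we turn a universal computer into a rule for changing
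two positive integers. Let $\sigma_0,\sigma_1,\dots$ be a standard
enumeration of the partial computable functions from
$\NN=\{0,1,\dots\}$ to~$\Ical$. By the \emph{output of~$\sigma_e$} we
mean the sequence $\sigma_e(0),\sigma_e(1),\dots$, cut off before its
first undefined term.

A \emph{Collatz function} of modulus~$q$ is a self-map of the positive
integers of the form
\[
  C(qn+r)=m_rn+\ell_r\qquad(n\ge0,\ 1\le r\le q),
\]
where~$m_r$ and~$\ell_r$ are positive integers. We call~$r$ the
\emph{digit} of~$qn+r$. The next result is a form of Conway's
construction~\cite{Con}.

\begin{proposition}
\label{prop:conway}
There are a Collatz function~$C$, a labeling of its digits by
instructions and blanks, and a computable sequence~$(a_e)$ of positive
integers with the following property. The nonblank labels of the digits
of $a_e,C(a_e),C^2(a_e),\dots$ form the output of~$\sigma_e$.
If~$\sigma_e$ is total, then this orbit is not eventually periodic.
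\end{proposition}

\begin{proof}
A register machine has states $1,\dots,S$ and counters
$n_1,\dots,n_m\in\NN$. In each state it either increases a specified
counter, or tests a specified counter and decreases it if it is
positive. It then moves to a state determined by the old state and the
result of the test. Such machines compute all partial computable
functions~\cite{Min}. Hence there is one, with some states labeled by
instructions, that behaves as follows. Started in state~$1$
with~$n_1=e$ and the other counters zero, it computes
$\sigma_e(0),\sigma_e(1),\dots$ in turn. After each computation it
passes once through a state labeled by the result, and it keeps a count
of the completed computations. It never halts, and all its other states
are blank.

Let $p_1=2,p_2,\dots,p_m$ be the first~$m$ primes, let~$\Pi$ be their
product, and put~$q=S\Pi$. When the machine is in state~$i$, we encode
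it by
\[
  a=S(n^*-1)+i,\qquad\text{where } n^*=p_1^{n_1}\cdots p_m^{n_m}.
\]
Write $n^*=\Pi n+n_0$ with $1\le n_0\le\Pi$. Then $a=qn+r$ with
$r=S(n_0-1)+i$, so the digit~$r$ determines the state and tells us which
counters vanish. It therefore determines the next state~$i'$ and the
factor $\mu\in\{1,p_j,1/p_j\}$ by which~$n^*$ changes. The next code is
\[
  (\mu q)\,n+S(\mu n_0-1)+i',
\]
and both~$\mu q$ and~$\mu n_0$ are positive integers. This defines~$C$.
We give~$r$ the label of the state~$i$ and put $a_e=S(2^e-1)+1$.
If~$\sigma_e$ is total, the count of completed computations is
unbounded, and so is the orbit.
\end{proof}

Fix~$C$ as in the proposition. Choose distinct elements
$\alpha_0,\alpha_1,\alpha_2$ and $\gamma_1,\dots,\gamma_q$ of
$k\cap\Ocal$, which we call \emph{vertices}. The following table lists
the directed \emph{edges}~$E$. It gives each edge a
\emph{rate}~$\kappa_E$, and for each digit~$r$ a
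\emph{successor}~$E_r$, a \emph{shift}~$\varsigma_{E,r}\ge0$, and an
operation.
\[
\begin{array}{c|c|c|c|l}
  E&\kappa_E&E_r&\varsigma_{E,r}&\text{operation}\\ \hline
  \alpha_1\alpha_2&q&\alpha_2\gamma_r&r-1
     &\text{first operation of the label of }r\\
  \alpha_2\gamma_j&m_j&\gamma_j\alpha_0&\ell_j-1
     &\text{second operation of the label of }j\\
  \gamma_j\alpha_0&q&\alpha_0\alpha_1&r-1&\text{idle}\\
  \alpha_0\alpha_1&q&\alpha_1\alpha_2&r-1&\text{idle}
\end{array}
\]
Note that~$E_r$ begins where~$E$ ends, and that an edge is determined by
its unordered pair of vertices.

\begin{definition}
A \emph{configuration} is a triple $c=(E,a,b)$, where~$E$ is an edge
and~$a,b$ are positive integers. The next configuration is
\[
  c^+=\begin{cases}
    (E,\ a-q,\ b+\kappa_E)&\text{if }a>q,\\
    (E_a,\ b+\varsigma_{E,a},\ 1)&\text{if }a\le q.
  \end{cases}
\]
We let~$\Psi_c$ be the waiting model in the first case, and the model of
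the operation attached to~$E$ and the digit~$a$ in the second.
\end{definition}

The configuration $(E,qn+r,1)$ leads, after~$n$ waiting steps and one
operation, to $(E_r,\kappa_En+\varsigma_{E,r}+1,1)$. Applying this four
times, we see that
\[
  (\alpha_1\alpha_2,a,1)\quad\text{leads to}\quad
  (\alpha_1\alpha_2,C(a),1).
\]
We call this passage a \emph{lap}, and we give it the label of the digit
of~$a$. Apart from waiting steps, a lap consists of the first and second
operations of its label, followed by two idle operations.

\section{Construction of the morphism}
\label{sec:gluing}

Our aim here is to place one copy of the tube in~$\PP^5$ for each
configuration~$c$, and to find a single morphism that is close
to~$\Psi_c$ on that copy. We start with a simple approximation lemma.

\begin{lemma}
\label{lem:runge}
Let $\Ccal\subset k^*$ be finite, and let $r_0\in|k^*|$ satisfy
$r_0<|c|$ for all $c\in\Ccal$. There is an~$r_1>0$ with the following
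property. For every function $\iota:\Ccal\to\{0,1\}$ and every~$\eta>0$
there is a $\theta\in k[T]$ such that
\begin{align*}
  |\theta(z)|&\le\eta|z|&&\text{if }|z|\le r_0,\\
  |\theta(z)-\iota(c)|&\le\eta&&\text{if $c\in\Ccal$ and $|z-c|\le r_1$.}
\end{align*}
\end{lemma}

\begin{proof}
Let~$L_c$ be the Lagrange interpolation polynomials of~$\Ccal$, and put
$L=\sum_c\iota(c)(T/c)^nL_c$. For large~$n$ we have $|L(z)|\le|\vp|$
when $|z|\le r_0$. Choose~$r_1$ so that $|L(z)-\iota(c)|\le|\vp|$ when
$|z-c|\le r_1$, for each of the finitely many functions~$\iota$. Let
$\theta=1-(1-L^j)^j$. Then $|\theta|\le|\vp|^j$ wherever $|L|\le|\vp|$,
and $|\theta-1|\le|\vp|^j$ wherever $|L-1|\le|\vp|$. As~$\theta(0)=0$,
Proposition~\ref{prop:KS}(c) gives $|\theta(z)|\le|\vp|^j|z|/r_0$ for
$|z|\le r_0$. It remains to take~$j$ large.
\end{proof}

Let~$V$ be the space of pairs $X=(X_0(T),X_1(T))$ of polynomials of
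degree at most~$2$ over~$K$. We identify~$V$ with~$K^6$ by taking
coefficients, and we write $y=y(X)\in K^2$ for the coefficient
of~$T^2$. Given $\nu\in k^*$ and a configuration $c=(\alpha\beta,a,b)$,
define a linear isomorphism $\Lambda_c:V\to K^6$ by
\[
  \Lambda_c(X)=\Bigl(y,\ \frac{X(\alpha)}{\nu\vp^a},\
     \frac{X(\beta)}{\nu\vp^b}\Bigr),
\]
and let $\Tcal_c=\Lambda_c^{-1}(\Tcal)\subset\PP(V)$. A lift of a point
of~$\Tcal_c$ is again called normalized if~$\|y\|=1$.

\begin{theorem}
\label{thm:gluing}
One can choose~$\nu$ and~$\delta$ so that the following hold.
\begin{itemize}
\item[(a)]
The sets~$\Tcal_c$ are pairwise disjoint, and normalized lifts of their
points have norm~$1$.
\item[(b)]
For every large~$d$ there is a morphism $\f:\PP(V)\to\PP(V)$ of
degree~$d$, with a lift~$\Phi$ defined over~$k$, such that
\[
  \Lambda_{c^+}\Phi(X)=\Psi_c(\Lambda_cX)+O(\vp\delta^2)
\]
for every~$c$ and every normalized lift~$X$ of a point of~$\Tcal_c$.
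\end{itemize}
In particular, $\f(\Tcal_c)\subset\Tcal_{c^+}$.
\end{theorem}

\begin{proof}
\emph{Step 1: Choice of~$\nu$ and~$\delta$.}
Let~$D\le1$ be the least distance between two vertices. We apply
Lemma~\ref{lem:runge} to the set of numbers
$(\gamma-\alpha)(\gamma-\beta)$, where $\alpha,\beta,\gamma$ are
distinct vertices, with $r_0=|\vp|D^2$. We choose~$\nu$ with
$|\nu|\le D\min\{r_0,r_1\}$. We apply the lemma a second time to
$\{\vp,\dots,\vp^q\}$ with radius~$|\vp|^{q+1}$, obtaining a
radius~$r_1'$, and we choose~$\delta$ with
$|\delta|\le\min\{r_1',|\vp|^5\}$.

For every~$X\in V$ we have
\begin{equation}
  \label{eqn:lagrange}
  X=y\,(T-\alpha)(T-\beta)
    +\frac{X(\alpha)(T-\beta)-X(\beta)(T-\alpha)}{\alpha-\beta}.
\end{equation}
If~$X$ is a normalized lift of a point of~$\Tcal_c$, then
$\|X(\alpha)\|=|\nu\vp^a|$ and $\|X(\beta)\|=|\nu\vp^b|$. These norms,
and the norm of the last term of~\eqref{eqn:lagrange}, are less
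than~$D^2$. Hence~$\|X\|=1$, and $\|X(\gamma)\|\ge D^2$ for every other
vertex~$\gamma$. So~$X$ determines~$c$, which proves~(a).

\emph{Step 2: The maps to be glued.}
Say that a polynomial map $H:V\to V$ \emph{respects} a vertex~$\gamma$
if both coordinates of~$H(X)(\gamma)$ lie in the ideal generated
by~$X_0(\gamma)$ and~$X_1(\gamma)$.

Let $c=(E,a,b)$ with $E=\alpha\beta$. Put~$r=a$ if~$a\le q$, and~$r=0$
otherwise. We claim that
\[
  \Gamma_{E,r}=\Lambda_{c^+}^{-1}\circ\Psi_c\circ\Lambda_c
\]
depends only on~$E$ and~$r$. For~$r=0$ this holds because~$As$ and~$Au$
are linear in~$s$ and~$u$. For~$r\ge1$ it holds because,
in~\eqref{eqn:model}, $s'$ is linear in~$u$ while~$y'$ and~$u'$ do not
involve~$u$. For the same reasons, $\Gamma_{E,r}$ respects~$\beta$,
and~$\Gamma_{E,0}$ also respects~$\alpha$. From~\eqref{eqn:split} we get
\[
  \Gamma_{E,r}(X)=\sum_{i=0,1}y_i^d\,\Gamma_{E,r,i}(X/y_i),
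\]
where the polynomial maps~$\Gamma_{E,r,i}$ are independent of~$d$ and
respect the same vertices.

We also need a morphism that respects every vertex. Let~$h\in k[T]$ be
monic of degree~$d$ and fix all the vertices; such a polynomial exists
for $d\ge q+3$. If $\ell=pT-p'$, put
\[
  h_*\ell=p^dT-p^dh(p'/p).
\]
This is homogeneous of degree~$d$ in~$(p,p')$ and is nonzero
when~$\ell\ne0$. Every polynomial of degree at most~$2$ is a
product~$\ell_1\ell_2$. By the theorem on symmetric functions, the
coefficients of $(h_*\ell_1)(h_*\ell_2)$ are forms of degree~$d$
over~$k$ in those of~$\ell_1\ell_2$. Applying this construction to~$X_0$
and~$X_1$ gives a homogeneous map $G:V\to V$ of degree~$d$ with no
nontrivial zero. If~$X_i$ vanishes at a vertex, then so does~$G(X)_i$.
Hence~$G$ respects every vertex.

\emph{Step 3: Definition of~$\Phi$.}
Let $0<\eta_1,\eta_2<1$. For $1\le r\le q$, the second application of
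Lemma~\ref{lem:runge} gives a polynomial~$\theta_r$, with
precision~$\eta_1$, for the characteristic function of~$\{\vp^r\}$. Put
$\theta_0=1-\sum_{r\ge1}\theta_r$. The first application gives a
polynomial~$\chi$, with precision~$\eta_2$, for the constant
function~$1$. For $Z\in V$ define
\begin{align*}
  H_{E,i}(Z)&=\sum_{r=0}^q\theta_r\bigl(Z_i(\alpha)/\nu\bigr)\,
      \Gamma_{E,r,i}(Z)\qquad(E=\alpha\beta),\\
  H_i(Z)&=\sum_E\Bigl(\prod_{\gamma\notin E}
      \chi\bigl(Z_i(\gamma)\bigr)\Bigr)H_{E,i}(Z).
\end{align*}
Since $\theta_r(0)=0$ for~$r\ge1$, the map~$H_{E,i}$ respects both
vertices of~$E$. Since~$\chi(0)=0$, the map~$H_i$ respects every vertex.
For $d\ge\max_i\deg H_i$ and $\varepsilon\in k$ we put
\[
  \Phi(X)=y_0^d\,H_0(X/y_0)+y_1^d\,H_1(X/y_1)+\varepsilon G(X).
\]
This is a homogeneous polynomial map of degree~$d$. We shall
choose~$\eta_1$, $\eta_2$, $d$ and~$\varepsilon$ in that order.

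\emph{Step 4: Estimates.}
Let~$c$, $E$ and~$r$ be as in Step~2, and let~$X$ be a normalized lift
of a point of~$\Tcal_c$. Define a norm on~$V$ by
\[
  \|Y\|_c=\max\bigl\{\|Y\|,\ |\vp|^{-a}\|Y(\alpha)\|,\
     |\vp|^{-b}\|Y(\beta)\|\bigr\}.
\]
Then~$\|X\|_c=1$. All constants~$B_j$ below are independent of~$c$
and~$X$. By the definition of~$c^+$, there is a~$B_0$ with
$\|\Lambda_{c^+}Y\|\le B_0\|Y\|_c$. Put $\eta_0=|\vp\delta^2|/B_0$. It
suffices to arrange that $\|\varepsilon G(X)\|_c\le\eta_0$ and that
\begin{equation}
  \label{eqn:goal}
  \bigl\|y_i^d\,(H_i-\Gamma_{E,r,i})(X/y_i)\bigr\|_c\le\eta_0
  \qquad(i=0,1).
\end{equation}
We use the following observation. If a fixed polynomial map~$H$
respects~$\alpha$ and~$\beta$, then~$\|H(Z)\|_c$ is bounded for
$\|Z\|_c\le|\vp|^{-1}$, uniformly in~$a$ and~$b$. If~$H$ respects
only~$\beta$, then the same is true of~$|\vp|^a\|H(Z)\|_c$.

Suppose first that $|y_i|\ge|\vp|$, and put $Z=X/y_i$. Then~$Z_i$ is a
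monic quadratic polynomial with
\[
  Z_i(\alpha)=\nu\vp^a\bigl(1+O(\delta/\vp)\bigr),\qquad
  Z_i(\beta)=\nu\vp^b\bigl(1+O(\delta)\bigr).
\]
For $1\le j\le q$, let~$\iota_j$ be~$1$ if~$j=r$ and~$0$ otherwise.
Whether~$a\le q$ or~$a>q$, the choice of~$\theta_j$ and~$\delta$ gives
\[
  \bigl|\theta_j\bigl(Z_i(\alpha)/\nu\bigr)-\iota_j\bigr|
     \le\eta_1|\vp|^{a-q}.
\]
Moreover
\[
  H_{E,i}-\Gamma_{E,r,i}
   =\sum_{j=1}^q\Bigl(\theta_j\bigl(Z_i(\alpha)/\nu\bigr)-\iota_j\Bigr)
      (\Gamma_{E,j,i}-\Gamma_{E,0,i}).
\]
The last factors respect~$\beta$, so
$\|(H_{E,i}-\Gamma_{E,r,i})(Z)\|_c\le B_1\eta_1$ with~$B_1$ independent
of~$\eta_1$. We now fix $\eta_1\le\eta_0/B_1$, and with it all the
maps~$H_{E',i}$.

By~\eqref{eqn:lagrange}, if~$\gamma\notin E$ then~$Z_i(\gamma)$ lies
within~$r_1$ of $(\gamma-\alpha)(\gamma-\beta)$. Hence
$|\chi(Z_i(\gamma))-1|\le\eta_2$. On the other hand,
\[
  \bigl|\chi\bigl(Z_i(\alpha)\bigr)\bigr|\le\eta_2|\vp|^a,\qquad
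  \bigl|\chi\bigl(Z_i(\beta)\bigr)\bigr|\le\eta_2|\vp|^b.
\]
So in the sum defining~$H_i(Z)$, the coefficient of~$H_{E,i}(Z)$ is
within~$\eta_2$ of~$1$. Consider an edge~$E'\ne E$. Each of the
vertices~$\alpha,\beta$ either lies on~$E'$, and then~$H_{E',i}$
respects it, or contributes one of the two small factors just displayed.
The second case occurs at least once, and all remaining factors have
absolute value at most~$1$. It follows that
$\|(H_i-H_{E,i})(Z)\|_c\le B_2\eta_2$ with~$B_2$ independent
of~$\eta_2$. We fix $\eta_2\le\eta_0/B_2$. This proves~\eqref{eqn:goal}
for $|y_i|\ge|\vp|$, whatever the value of~$d$.

Suppose next that $|y_i|<|\vp|$. Let~$d_1$ bound the degrees of the
maps~$H_i$ and~$\Gamma_{E,r,i}$. The polynomial map
$y_i^{d_1}(H_i-\Gamma_{E,r,i})(X/y_i)$ respects~$\beta$, and it
respects~$\alpha$ unless~$a\le q$. So the left side of~\eqref{eqn:goal}
is at most $B_3|\vp|^{d-d_1}$, with~$B_3$ independent of~$d$. This is at
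most~$\eta_0$ for all large~$d$.

Finally, fix such a~$d$. The norms~$\|G(X)\|_c$ are uniformly bounded,
so $\|\varepsilon G(X)\|_c\le\eta_0$ for all small~$\varepsilon$. The
Macaulay resultant of~$\Phi$ is a polynomial in~$\varepsilon$ whose
leading coefficient is the resultant of~$G$, which is nonzero. We may
therefore choose a small~$\varepsilon\in k$ for which~$\Phi$ defines a
morphism. This proves~(b), and the last assertion follows from
Lemma~\ref{lem:models}(a).
\end{proof}

We fix~$\f$ and~$\Phi$ as in Theorem~\ref{thm:gluing}. By means
of~$\Lambda_c$ we speak of the registers of a point of~$\Tcal_c$, and of
the point lying in~$\Tcal_0$, $\Tcal_\infty$ or~$\Wcal$. For~$e\in\NN$
we put
\[
  U_e=\Tcal_{(\alpha_1\alpha_2,\,a_e,\,1)}.
\]
Follow the configurations that start from $(\alpha_1\alpha_2,a_e,1)$.
Let~$n_j$ be the number of steps up to the end of the $j$th nonblank
lap, if that lap exists, with~$n_0=0$. Let~$c_j$ be the configuration
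after~$n_j$ steps. Both depend on~$e$.

\begin{proposition}
\label{prop:execute}
Suppose that $\sigma_e(0),\dots,\sigma_e(j)$ are defined, and let
$I=\sigma_e(j)$. Let $P\in\Tcal_{c_j}$, and put
$P'=\f^{n_{j+1}-n_j}(P)\in\Tcal_{c_{j+1}}$.
\begin{itemize}
\item[(a)]
If $I=\fetch_*$ and~$P$ lies in~$\Tcal_*$, then~$P'$ lies in~$\Wcal$.
\item[(b)]
Suppose that~$I$ is an assignment, that~$P$ lies in~$\Wcal$ and has
registers~$(z,w,t)$, and that the first coordinate of~$I(z,w,t)$ is
integral. Then~$P'$ lies in~$\Wcal$ and has registers
\[
  I(z,w,t)+O(\vp^3).
\]
\end{itemize}
\end{proposition}

\begin{proof}
The passage from~$P$ to~$P'$ consists of some blank laps followed by one
lap labeled~$I$. By Theorem~\ref{thm:gluing}, Lemma~\ref{lem:models}
applies at each step. Waiting and idle steps preserve each of~$\Tcal_0$,
$\Tcal_\infty$ and~$\Wcal$, which gives~(a).

For~(b), each step acts on the registers as described in
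Lemma~\ref{lem:models}(c), with an error $O(\delta/\vp)$, which is
$O(\vp^4)$. A lap exchanges~$w$ and~$t$ four times. Apart from errors,
therefore, a blank lap acts as the identity and the last lap acts
as~$I$. Only the one arithmetic step can enlarge the errors. It does so
by a factor of at most~$|\vp|^{-1}$, since $|z|\le1$ and
$|w|,|t|\le|\vp|^{-1}$. In particular the point stays in~$\Wcal$
throughout.
\end{proof}

When the hypotheses of~(b) hold, we call~$I$ \emph{legal} for~$P$.

\section{Expansion at an algebraic point}
\label{sec:expansion}

We now give a sequence of instructions that destroys equicontinuity at
one point. It imitates the expansion of a number in powers of a
uniformizer. The register~$z$ holds the number, and~$w$ holds the
current candidate for the uniformizer.

Let~$R$ be~$\ZZ$, $\FF_p$ or
$\ZZ[\lambda_1^{\pm1},\dots,\lambda_\rho^{\pm1}]$ in the three cases
of~\eqref{eqn:fields}. The residue field of~$k$ is perfect and is the
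fraction field of the image of~$R$. So for each $z\in\kbar\cap\Ocal$
there is an $f\in R[T]$ with
\begin{equation}
  \label{eqn:f}
  |f(z)|<1,\qquad|f'(z)|=1.
\end{equation}
Any element of~$R$ can be added to the register~$z$ by means of the
assignments $z\gets z\pm1$ and $z\gets\lambda_i^{\pm1}z$. Thus we can
replace~$z$ by~$f(z)$ as follows: issue $t\gets z$ and $z\gets0$, and
then apply Horner's rule using $z\gets zt$.

\begin{definition}
Let $P\in U_e\cap\PP^5(\kbar)$. The \emph{procedure for~$P$} issues
instructions from some index~$j_0$ on. In choosing the instruction with
index~$j$ it consults the point~$\f^{n_j}(P)$, which we call the
\emph{target}. It first issues~$\fetch_0$ or~$\fetch_\infty$, according
as the target lies in~$\Tcal_0$ or~$\Tcal_\infty$, and then $w\gets\vp$.
After that it repeats the following \emph{round}, in which~$z$ and~$w$
are the current registers of the target.
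\begin{itemize}
\item[(i)]
Take the first~$f$ satisfying~\eqref{eqn:f} in a fixed effective
enumeration of~$R[T]$, and issue the instructions that replace~$z$
by~$f(z)$.
\item[(ii)]
If now $|z|>|w|$, issue $w\gets z$ and end the round.
\item[(iii)]
Otherwise put $\omega=|w|$, and repeat the following until~$\omega=1$.
If $\omega\le|\vp|$, issue $z\gets z/\vp$ and divide~$\omega$ by~$|\vp|$.
If $\omega>|\vp|$, issue $z\gets zw$ and multiply~$\omega$ by~$|w|$.
\end{itemize}
\end{definition}

\begin{lemma}
\label{lem:round}
Suppose that~$\sigma_e$ follows the procedure during a round, and that
at the start of the round the target lies in~$\Wcal$ and has
$w=w_*+O(\vp^3)$, where $|\vp|\le|w_*|<1$. Let~$Q$ be a point of the
current tube that lies in~$\Wcal$ and has registers~$z=z_0$ and
$w=w_*+O(\vp^3)$.
\begin{itemize}
\item[(a)]
The instructions in~\textup{(i)} are legal along the orbit of~$Q$. They
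lead to $z=f(z_0)+O(\vp^3)$ and $w=w_*+O(\vp^3)$.
\item[(b)]
If the round uses~\textup{(iii)}, then it is finite, and there is a
$\mu\in K$ with $|\mu|=|w_*|^{-1}$, independent of~$Q$, for which the
following holds. If $|f(z_0)|\le|w_*|$, then all instructions of the
round are legal along the orbit of~$Q$, and they lead to
\[
  z=\mu f(z_0)+O(\vp),\qquad w=w_*+O(\vp^3).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) After $t\gets z$ all three registers are integral. The remaining
assignments in~(i) preserve~$\Ocal^3$ and do not increase distances
there. So the claim follows from Proposition~\ref{prop:execute}(b).

(b) As long as the instructions are legal, $w$ remains $w_*+O(\vp^3)$,
so that $|w|=|w_*|$. Start with~$\mu=1$, divide~$\mu$ by~$\vp$ at each
instruction $z\gets z/\vp$, and multiply it by~$w_*$ at each
instruction $z\gets zw$. Then $\omega=|\mu w_*|$, and the rule in~(iii)
maintains
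\[
  |\vp|^2<|\mu w_*|\le1.
\]
We prove by induction that the instructions are legal and that
\begin{equation}
  \label{eqn:induct}
  z=\mu f(z_0)+O(\vp\mu w_*).
\end{equation}
At the start, \eqref{eqn:induct} follows from~(a). If it holds at some
moment, then $|z|\le|\mu w_*|=\omega$, so the next instruction is legal.
That instruction multiplies~$z$ and~$\mu$ by the same factor, up to an
error~$O(\vp^3)$ in~$z$. Since $|\vp|^3<|\vp\mu w_*|$, the
estimate~\eqref{eqn:induct} persists. This argument applies in
particular to the target, which satisfies $|f(z_0)|\le|w_*|$ by~(a)
because the round uses~(iii).

Finally, $|w_*|$ is a rational power of~$|\vp|$. So after finitely many
multiplications~$\omega$ is an integral power of~$|\vp|$, and one more
division gives~$\omega=1$. Then~\eqref{eqn:induct} is the assertion.
\end{proof}

At the first round the target satisfies the hypothesis of the lemma
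with~$w_*=\vp$. A round that uses~(iii) preserves the hypothesis. A
round that uses~(ii) replaces~$|w|$ by a larger number that is still
less than~$1$, by~\eqref{eqn:f}. Hence the hypothesis holds at every
round for as long as~$\sigma_e$ follows the procedure.

\begin{proposition}
\label{prop:expand}
Let $P\in U_e\cap\PP^5(\kbar)$. Suppose that~$\sigma_e$ is total and
follows the procedure for~$P$ from some index on. Then every
neighborhood of~$P$ contains a point $Q\in\PP^5(\kbar)$ such that
\[
  \Delta\bigl(\f^n(P),\f^n(Q)\bigr)\ge|\vp|\qquad\text{for some }n.
\]
\end{proposition}

\begin{proof}
Since~$\f$ is defined over~$k$, the registers of the target always lie
in the finite extension~$k(P)$, whose value group is discrete. Each use
of~(ii) increases~$|w|$ within the interval $[\,|\vp|,1)$, so~(ii) is
used only finitely often. Choose a round after which it is not used
again. Suppose that the next round starts at index~$j$, let
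$P'=\f^{n_j}(P)$, and let~$w_*$ be the register~$w$ of~$P'$.

Let $(X_0,X_1)\in V$ lift~$P'$. For~$\zeta\in\Ocal$, let~$P'_\zeta$ be
the point with lift
\[
  (X_0,\ X_1+\vp\zeta X_0).
\]
This substitution acts on~$y$, $s$ and~$u$ by the same element of
$\operatorname{GL}_2(\Ocal)$, so it preserves~$\Tcal_{c_j}$. It
adds~$\zeta$ to the register~$z$ and leaves~$w$ and~$t$ unchanged.

Put $D_i=\{\zeta:|\zeta|\le|w_*|^i\}$. We claim that for $\zeta\in D_i$,
the orbit of~$P'_\zeta$ lies in~$\Wcal$ after~$i$ rounds, that it has
$w=w_*+O(\vp^3)$ there, and that its first register~$z_i(\zeta)$
satisfies
\begin{equation}
  \label{eqn:similar}
  |z_i(\zeta)-z_i(\zeta')|=|w_*|^{-i}|\zeta-\zeta'|
  \qquad(\zeta,\zeta'\in D_i).
\end{equation}
This is clear for~$i=0$. Assume it for~$i$, and let~$f$ and~$\mu$ belong
to the next round. For $\zeta\in D_{i+1}$ we have
$|z_i(\zeta)-z_i(0)|\le|w_*|<1$. By~\eqref{eqn:f}, the polynomial~$f$ is
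an isometry on the residue class of~$z_i(0)$. Since
$|f(z_i(0))|\le|w_*|$, we get $|f(z_i(\zeta))|\le|w_*|$. So
Lemma~\ref{lem:round}(b) applies, and
\[
  z_{i+1}(\zeta)=\mu f\bigl(z_i(\zeta)\bigr)+\psi(\zeta),
  \qquad|\psi(\zeta)|\le|\vp|\qquad(\zeta\in D_{i+1}).
\]
The first term multiplies distances by exactly~$|w_*|^{-i-1}$. The
function~$\psi$ is rational and has no poles in~$D_{i+1}$, so it is
analytic there. By Proposition~\ref{prop:KS}(c), it multiplies distances
by at most $|\vp|\,|w_*|^{-i-1}$. This proves the claim for~$i+1$.

Now take $\zeta=w_*^i$. By~\eqref{eqn:similar}, after~$i$ rounds the
coordinates $x=\vp z$ along the orbits of~$P'$ and~$P'_\zeta$ are at
distance~$|\vp|$. Both points have lifts with $y_0=1$ and norm~$1$, so
their chordal distance is at least~$|\vp|$. As $i\to\infty$ the
points~$P'_\zeta$ tend to~$P'$. The map~$\f^{n_j}$ is open by
Proposition~\ref{prop:KS}(b), so every neighborhood of~$P$ contains a
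preimage~$Q$ of one of them. For fixed~$n$, the condition
$\Delta(\f^n(P),\f^n(Q))\ge|\vp|$ is open in~$Q$, because the metric is
nonarchimedean. We may therefore take~$Q$ algebraic over~$k$.
\end{proof}

\section{An open subset of the Julia set}
\label{sec:proof}

In this final section we choose~$e$ so that the procedure is applied to
every algebraic point of~$U_e$ in turn. We need two facts from
computability theory.

The first is Smith's theorem that the valuation of a computable valued
field extends computably to some computable algebraic
closure~\cite[Theorem~3]{Smi}; see also~\cite[\S3]{HT}. All extensions
of the valuation of~$k$ to~$\kbar$ are conjugate. So we may assume that
we can enumerate~$\kbar$, perform its field operations, and decide
inequalities $|a|\le|b|$.

The second is the recursion theorem with
parameters~\cite[\S11.2]{Rog}. If $\Sigma(e,m,j)$ is a partial
computable function with values in~$\Ical$, then there is a total
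computable function~$e(m)$ such that
\begin{equation}
  \label{eqn:recursion}
  \sigma_{e(m)}(j)=\Sigma\bigl(e(m),m,j\bigr)\qquad\text{for all $m,j$},
\end{equation}
where each side is defined exactly when the other is.

\begin{theorem}
\label{thm:dichotomy}
There is a computable function~$e(m)$ with the following properties.
\begin{itemize}
\item[(a)]
If the $m$th Turing machine does not halt, then
$U_{e(m)}\subset\Fatou(\f)$.
\item[(b)]
If it halts, then $U_{e(m)}\subset\Julia(\f)$, and the
sets~$\f^n(U_{e(m)})$ for~$n\ge0$ are pairwise disjoint.
\end{itemize}
\end{theorem}

\begin{proof}
Given~$e$, we can effectively list all pairs~$(P,l)$ with
$P\in U_e\cap\PP^5(\kbar)$ and~$l\in\NN$. We also fix an effective list
of $\PP^5(\kbar)\times\NN$. Call~$(Q,n)$ a \emph{witness} for~$(P,l)$ if
\[
  \Delta(P,Q)\le|\vp|^l\qquad\text{and}\qquad
  \Delta\bigl(\f^n(P),\f^n(Q)\bigr)\ge|\vp|.
\]
This condition is decidable, because~$\f$ is a fixed morphism over~$k$.

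Consider the following strategy for issuing instructions. It treats the
pairs~$(P,l)$ in order. For a given pair it runs the procedure for~$P$,
and after the $i$th round it examines the first~$i$ pairs~$(Q,n)$. If
one of them is a witness for~$(P,l)$, it moves on to the next pair.
To produce the instructions with indices $0,\dots,j$, the strategy needs
to know only~$e$ and $n_0,\dots,n_j$.

We define $\Sigma(e,m,j)$ by the following algorithm. Run the $m$th
Turing machine until it halts. Next follow the configurations starting
from $(\alpha_1\alpha_2,a_e,1)$ until~$j$ nonblank laps have been
completed. This yields $n_0,\dots,n_j$ and the labels of those laps. Now
let the strategy produce its instructions with indices $0,\dots,j$. If
one of the first~$j$ differs from the corresponding label, run forever.
Otherwise return the last one. Choose~$e(m)$ as
in~\eqref{eqn:recursion}, and write $e=e(m)$.

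(a) In this case~$\sigma_e$ is nowhere defined, so every lap is blank
and only the waiting and idle models occur. By
Lemma~\ref{lem:models}(a) and Theorem~\ref{thm:gluing}, we have
$\|\Phi^n(X)\|=1$ for all~$n$ and all normalized lifts~$X$ of points
of~$U_e$. Hence~$\hat g_\Phi$ vanishes on~$U_e$, and
$U_e\subset\Fatou(\f)$ by Proposition~\ref{prop:KS}(a).

(b) We first show that~$\sigma_e$ is total and follows the strategy.
Suppose that $\sigma_e(0),\dots,\sigma_e(j-1)$ are defined and follow
it. By Proposition~\ref{prop:conway}, the first~$j$ nonblank laps exist
and have these labels. So the algorithm finds $n_0,\dots,n_j$ and meets
no discrepancy. By Proposition~\ref{prop:execute} and
Lemma~\ref{lem:round}, the target lies in~$\Wcal$ whenever its registers
are consulted, and the search for~$f$ in~\eqref{eqn:f} terminates. Thus
$\sigma_e(j)=\Sigma(e,m,j)$ is defined and is the next instruction of
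the strategy.

If the strategy stayed with one pair~$(P,l)$ forever, then~$\sigma_e$
would follow the procedure for~$P$ from some index on. By
Proposition~\ref{prop:expand} a witness would exist. Each round is
finite, so the witness would be found, a contradiction. Hence every
pair has a witness.

It follows that the iterates of~$\f$ are not equicontinuous at any point
of $U_e\cap\PP^5(\kbar)$. These points are dense in~$U_e$
and~$\Julia(\f)$ is closed, so $U_e\subset\Julia(\f)$.

By Proposition~\ref{prop:conway}, the orbit of~$a_e$ under~$C$ is not
eventually periodic, so no configuration occurs twice. The
sets~$\f^n(U_e)$ therefore lie in distinct tubes, and these are disjoint
by Theorem~\ref{thm:gluing}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write vectors in~$K^{N+1}$ as~$(X,x')$ with $X\in V$ and
$x'=(x_6,\dots,x_N)$. The map
\[
  \tilde\Phi(X,x')=\bigl(\Phi(X),x_6^d,\dots,x_N^d\bigr)
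\]
lifts a morphism~$\tilde\f$ of~$\PP^N$. Let~$\tilde U_e$ be the set of
points~$(X:x')$ such that~$X$ lifts a point of~$U_e$ and
$\|x'\|\le\|X\|$. For such points, Lemma~\ref{lem:models}(a) gives
\[
  \|\Phi^n(X)\|\ge\|X\|^{d^n}\ge\|x'\|^{d^n},
\]
so $\hat g_{\tilde\Phi}(X:x')=\hat g_\Phi(X)$. By
Proposition~\ref{prop:KS}(a), and because the projection
$(X:x')\mapsto X$ commutes with the maps, Theorem~\ref{thm:dichotomy}
holds equally for~$\tilde\f$ and the sets~$\tilde U_{e(m)}$.

From~$m$ we can compute a $k$-rational point of~$\tilde U_{e(m)}$, for
instance the one with $y=s=u=(1,0)$ and~$x'=0$. It lies
in~$\Fatou(\tilde\f)$ exactly when the $m$th Turing machine does not
halt. So membership in~$\Fatou(\tilde\f)$ is undecidable.

Now fix a machine that halts, let $e=e(m)$, and let
$(y,s,u)=\Lambda_cX$ for $c=(\alpha_1\alpha_2,a_e,1)$. In the
$k$-linear coordinates
\[
  \Bigl(y,\ \frac{s-y}{\delta},\ \frac{u-y}{\vp\delta},\ x'\Bigr),
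\]
the set~$\tilde U_e$ is exactly the set~$U$ of Theorem~\ref{thm:main}.
A linear change of coordinates is bi-Lipschitz for the chordal metric,
so it preserves Fatou and Julia sets. Hence~$\tilde\f$, written in these
coordinates, has properties~(a), (b) and~(c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:puiseux}]
If~$\kappa$ has infinite transcendence degree, apply
Theorem~\ref{thm:large}. Otherwise let $\lambda_1,\dots,\lambda_\rho$ be
a transcendence basis of~$\kappa$. Then $K=\CC_k$ for
$k=\QQ(\lambda_1,\dots,\lambda_\rho,\vp)$, and Theorem~\ref{thm:main}
applies.
\end{proof}

\end{document}
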